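\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\evol}{\operatorname{evol}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}

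\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\sc Proof.}\ }
\newcommand{\epf}{\hfill$\Box$\medskip}
\newcommand{\rem}{\medskip\noindent{\sc Remark.}\ }
\newcommand{\defn}{\medskip\noindent{\sc Definition.}\ }

\begin{document}

\title[Integrating Infinite--Dimensional Lie Algebras]
{Integrating Infinite--Dimensional Lie Algebras to Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Lie's third theorem for tame Fr\'echet Lie algebras. Such an
algebra belongs to a local Lie group as soon as the linear equation
$\dot Y=[X(t),Y]$ is well--posed with tame estimates, and to a regular Lie
group if, in addition, its periods are discrete. Both conditions are
necessary in the tame category. The first follows from commutator estimates
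and the second from the existence of a sufficiently faithful representation.
We deduce a closed subgroup theorem for diffeomorphism groups, and construct
a Fr\'echet Lie group for the unitary form of every symmetrisable Kac--Moody
algebra and of the Monster Lie algebra.
\end{abstract}
\maketitle

\section{Introduction}

Lie's third theorem asserts that every finite--dimensional real Lie algebra
belongs to a Lie group. The Banach case was settled by van Est and Korthagen
\cite{EK}: the Baker--Campbell--Hausdorff series always provides a local
group, which enlarges to a global one exactly when a certain group of periods
is discrete. The series is of no help for Fr\'echet Lie algebras such as that
of the vector fields on a circle, whose exponential map is not a chart. For
these, product integrals give a good version of Lie's {\it second} theorem.
They integrate homomorphisms into the Lie algebra of a regular Lie group
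\cite{Mi} and, as Toledano Laredo showed, unitary representations subject to
commutator estimates \cite{TL}. Both results start from a Lie group. When
only a Lie algebra $\cL$ is given, one can still form the abstract group of
homotopy classes of paths in $\cL$, called the Thurston group in
\cite[\S 5.2]{TL}. This is the route taken in finite dimensions by
Duistermaat and Kolk \cite[\S 1.14]{DK}. Leslie showed that, for suitable
$\cL$, the paths form a Lie group and the homotopy classes a diffeological
one \cite{Le1,Le2}. What has been missing is a chart. We refer to
\cite[ch.~VI]{Ne} for a survey of the problem.

Kac--Moody algebras are the natural test case. Those of affine type are
integrated by loop groups \cite{GW}. In indefinite type, the estimates of Kac
and Peterson \cite{KP} lead to a smooth completion of the unitary form, which
Suto \cite{Su} and Rodriguez--Carrington \cite{RC} exponentiated to a group
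of unitary operators. There is however no geometric model from which to read
off a manifold structure and, to our knowledge, no Lie group with this Lie
algebra has been constructed.

In this paper we solve the integration problem for Lie algebras which are
tame in the sense of Hamilton \cite{Ha}. Thus $\cL$ is a tame Fr\'echet space
with norms $\|\cdot\|_{0}\leq\|\cdot\|_{1}\leq\cdots$ and, for some $r$ and
all $n$,
\begin{equation}\label{eq:bracket}
\|[X,Y]\|_{n}\leq C_{n}\bigl(\|X\|_{n+r}\|Y\|_{r}+\|X\|_{r}\|Y\|_{n+r}\bigr).
\end{equation}
Our hypothesis is that, for any continuous path $X$ in $\cL$, the {\it
linear} equation
\begin{equation}\label{eq:adjoint}
\dot Y(t)=[X(t),Y(t)]
\end{equation}
is uniquely solvable, with tame estimates. We show that $\cL$ is then the Lie
algebra of a local Lie group. It is the Lie algebra of a regular Lie group if
and only if its periods are discrete, and the Thurston group is then such a
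Lie group. Conversely, both conditions hold for any tame Lie group whose
product integral is a smooth tame map (theorem \ref{th:main}).

Neither condition can be omitted. The complex vector fields on the circle fail
the first and belong to no Lie group \cite{Lem}, while the examples of
\cite{EK} fail the second. Both can be checked in practice. The first
follows from a commutator estimate in the adjoint representation. The second
holds whenever some representation satisfying the estimates of \cite{TL} has
a vector $v$ for which $X\mapsto\pi(X)v$ is a topological embedding. In that
situation the group required in \cite{TL} need no longer be supplied.

The proof rests on a choice of coordinates. Decompose $x\in\cL$ into pieces
$\Delta_{0}x,\Delta_{1}x,\ldots$ of exponentially increasing frequency and
consider, at first formally,
\begin{equation}\label{eq:chart}
\Phi(x)=\cdots\exp(\Delta_{2}x)\exp(\Delta_{1}x)\exp(\Delta_{0}x).
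\end{equation}
The form $\theta=d\Phi\,\Phi^{-1}$ can be defined from \eqref{eq:adjoint}
alone. In $\theta_{x}(y)$, the piece $\Delta_{k}y$ is conjugated only by
factors of frequency at least its own. Every derivative lost in a bracket can
therefore be charged to $x$, so that $\theta_{x}-1$ is a {\it smoothing}
operator and $\theta_{x}$ is inverted by a Neumann series. It is at this
point that the exponential map fails. The Maurer--Cartan equation then shows
that the linearisation of $\theta_{x}(\dot x)=X(t)$ is the inhomogeneous form
of \eqref{eq:adjoint}, and the Nash--Moser theorem yields the group law.
Formula \eqref{eq:chart} is a version of the classical canonical coordinates
of the second kind. Infinite ordered products have served as coordinates on
loop groups \cite{PP}, and the sorting of a bilinear expression by frequency
is familiar from Bony's paraproducts \cite{Bo}.

The paper is organised as follows. In \S\ref{se:ODE} we study linear
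evolution equations in tame spaces and relate them to commutator estimates.
The group of paths in $\cL$ and its Maurer--Cartan form are set up in
\S\ref{se:paths}. In \S\ref{se:coordinates} we invert $\theta$ and solve the
non--linear evolution equation. The integration theorem is proved in
\S\ref{se:integrating}, along with its consequences for subalgebras and
representations. In \S\ref{se:applications} we apply it to closed subgroups
of diffeomorphism groups, and to Kac--Moody and Borcherds algebras.

\section{Time--dependent ODE's in tame spaces}\label{se:ODE}

\subsection{Tame spaces}\label{ss:tame}

Smooth maps and Lie groups are understood as in \cite{Mi,GN}. We set
$I=[0,1]$. The constants $C,C_{n}$ may change from line to line.

We recall the terminology of \cite{Ha}. A graded Fr\'echet space is one
equipped with an increasing sequence of semi--norms $\|\cdot\|_{n}$,
$n\geq0$, defining its topology. A continuous map $f$ between open subsets
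of graded spaces is {\it tame} if each point has a neighbourhood on which
$\|f(x)\|_{n}\leq C_{n}(1+\|x\|_{n+r})$ for some $r$ and all $n$. It is {\it
smooth tame} if it is smooth and all its derivatives are tame. Both classes
are closed under composition. For a Banach space $B$, let $\Sigma(B)$ be the
space of sequences $(b_{k})_{k\geq0}$ in $B$ for which all the norms
$\sum_{k}e^{nk}\|b_{k}\|$ are finite. A graded space $E$ is {\it tame} if,
for some $B$, there are tame linear maps $\iota:E\to\Sigma(B)$ and
$\kappa:\Sigma(B)\to E$ with $\kappa\iota=\id$. A tame Lie group is one whose
transition maps, multiplication and inversion are smooth tame.

For example, let $A\geq1$ be a self--adjoint operator on a Hilbert space. The
{\it Hilbert scale} $\bigcap_{n}\cD(A^{n})$, with norms
$\|v\|_{n}=\|A^{n}v\|$, is tame, as the spectral projections of $A$ for the
intervals $[e^{k},e^{k+1})$ show. We grade $C(I,E)$ and $C(I^{2},E)$ by the
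suprema of the semi--norms of $E$. If $E$ is tame then so is $C(I,E)$, since
$C(I,\Sigma(B))$ is tamely isomorphic to $\Sigma(C(I,B))$. By compactness of
$I$, composition with a smooth tame map is a smooth tame map on spaces of
continuous paths. We shall use the following results of
\cite[thms.~I.5.3.1, II.3.1.1 and III.1.1.1]{Ha}, in which all spaces are
tame.

\begin{theorem}[Hamilton]\label{th:hamilton}
\hfill
\begin{enumerate}
\item[(i)] Let $T(x)$ be a family of invertible linear maps such that
$(x,y)\mapsto T(x)y$ is smooth tame. If $(x,y)\mapsto T(x)^{-1}y$ is tame,
then it is smooth tame.
\item[(ii)] Let $f$ be a smooth tame map such that $Df(x)$ is invertible for
every $x$ in its domain and $(x,y)\mapsto Df(x)^{-1}y$ is smooth tame. Then
$f$ is locally invertible and its local inverses are smooth tame.
\end{enumerate}
\end{theorem}

Let $E$ be tame, and let $\iota$ and $\kappa$ lose at most $r$ derivatives.
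Set $\Delta_{k}=\kappa p_{k}\iota$, where $p_{k}$ is the projection of
$\Sigma(B)$ onto the $k$th term. For $n\geq r$ we have
$\|\Delta_{k}x\|_{m}\leq Ce^{k(m-n+2r)}\|x\|_{n}$. Shifting the grading of
$E$ by $r$ affects no tameness property. We may therefore assume that, for
some integer $b\geq0$ and all $m,n\geq0$,
\begin{equation}\label{eq:blocks}
x=\sum_{k\geq0}\Delta_{k}x,\qquad
\|\Delta_{k}x\|_{m}\leq C_{m,n}\,e^{k(m-n+b)}\|x\|_{n}.
\end{equation}
In particular, $\|\cdot\|_{0}$ is a norm.

\begin{lemma}\label{le:isolated}
Let $f$ be a smooth map from a neighbourhood of $0$ in a tame space $E$ to a
locally convex space. If $f(0)=0$ and $Df(0)$ is a topological embedding, then
$0$ is an isolated zero of $f$.
\end{lemma}
\pf
Choose a continuous semi--norm $p$ with $\|x\|_{0}\leq p(Df(0)x)$. By Taylor's
formula and the continuity of $D^{2}f$, there is an $m$ such that
$p(f(x)-Df(0)x)\leq C\|x\|_{m}^{2}$ near $0$. Let $m'=2m+2b+2$. Using
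\eqref{eq:blocks} with $n=0$ and with $n=m'$, we get
$\|\Delta_{k}x\|_{m}^{2}\leq Ce^{-2k}\|x\|_{0}\|x\|_{m'}$, whence
$\|x\|_{m}^{2}\leq C\|x\|_{0}\|x\|_{m'}$. A zero of $f$ close to $0$ thus
satisfies $\|x\|_{0}\leq C\|x\|_{0}\|x\|_{m'}$, and vanishes if
$C\|x\|_{m'}<1$.
\epf

\subsection{Flows}

Let $\cL$ be a real, graded Fr\'echet Lie algebra and $\cP=C(I,\cL)$. By a
{\it module} we mean a representation $\pi$ of $\cL$ on a graded Fr\'echet
space $V$ such that $(X,v)\mapsto\pi(X)v$ is continuous.

\defn A module $V$ {\it has a flow} if the following conditions hold.
\begin{enumerate}
\item[(F1)] For any $X\in\cP$, $s\in I$ and $v\in V$, the problem
$\dot\xi=\pi(X)\xi$, $\xi(s)=v$ has a unique solution $\xi\in C^{1}(I,V)$. We
write $\xi(t)=P^{V}_{X}(t,s)v$.
\item[(F2)] For any $X_{0}\in\cP$ and $n$, there are $m$, $C$ and a
neighbourhood of $X_{0}$ on which $\|P^{V}_{X}(t,s)v\|_{n}\leq C\|v\|_{m}$
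for all $t,s,v$.
\end{enumerate}
The flow is {\it tame} if every $X_{0}\in\cP$ has a neighbourhood on which,
for some $r$ and all $n,t,s,v$,
\begin{equation}\label{eq:tame flow}
\|P^{V}_{X}(t,s)v\|_{n}\leq C_{n}\bigl(\|v\|_{n+r}+\|X\|_{n+r}\|v\|_{r}\bigr).
\end{equation}
Note that \eqref{eq:tame flow} implies (F2).

\begin{lemma}\label{le:flow}
Let $V$ have a flow $P=P^{V}$. Then $P_{X}(t,s)P_{X}(s,u)=P_{X}(t,u)$, and
$P_{X}(t,s)v$ is jointly continuous in $(X,t,s,v)$. For $w\in C^{1}(I,V)$ and
$X'\in\cP$,
\begin{align}
\partial_{s}\bigl(P_{X}(t,s)w(s)\bigr)
&=P_{X}(t,s)\bigl(\dot w(s)-\pi(X(s))w(s)\bigr),\label{eq:backward}\\
P_{X'}(t,s)v-P_{X}(t,s)v
&=\int_{s}^{t}P_{X'}(t,u)\pi(X'(u)-X(u))P_{X}(u,s)v\,du.\label{eq:difference}
\end{align}
For $\eta\in C(I,V)$, the unique solution of $\dot\xi=\pi(X)\xi+\eta$,
$\xi(0)=0$ is $\xi(t)=\int_{0}^{t}P_{X}(t,u)\eta(u)du$.
\end{lemma}
\pf
The first identity follows from uniqueness. It gives
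\[
P_{X}(t,s+h)w(s+h)-P_{X}(t,s)w(s)
=P_{X}(t,s+h)\bigl(w(s+h)-P_{X}(s+h,s)w(s)\bigr).
\]
For constant $w$, this and (F2) show that $P_{X}(t,s)v$ is continuous in $s$,
uniformly in $t$, and hence continuous in $(t,s,v)$. Dividing by $h$, we then
obtain \eqref{eq:backward}. Applying \eqref{eq:backward} for $X'$ to
$w(u)=P_{X}(u,s)v$ and integrating yields \eqref{eq:difference}, which with
(F2) gives the continuity in $X$. The last claim follows by differentiating
$P_{X}(t,0)\int_{0}^{t}P_{X}(0,u)\eta(u)du$.
\epf

\subsection{Commutator estimates}

Suppose that $V$ is a Hilbert scale, with inner products
$(v,w)_{n}=(A^{n}v,A^{n}w)$. The next criterion is the usual energy method.
When $\pi(X)$ is skew--symmetric, its hypothesis is a bound on the commutator
$[A^{n},\pi(X)]$.

\begin{proposition}\label{pr:energy}
Assume that, for some $r$ and all $n$, $X\in\cL$ and $v\in V$,
\begin{equation}\label{eq:energy}
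|\re(\pi(X)v,v)_{n}|\leq
C_{n}\bigl(\|X\|_{r}\|v\|_{n}+\|X\|_{n+r}\|v\|_{r}\bigr)\|v\|_{n}.
\end{equation}
Then $V$ has a tame flow.
\end{proposition}
\pf
If $\dot\xi=\pi(X)\xi+\eta$ and $n\geq r$, Gronwall's inequality gives
\begin{equation}\label{eq:gronwall}
\|\xi(t)\|_{n}\leq e^{2C_{n}\|X\|_{n+r}}
\bigl(\|\xi(s)\|_{n}+\sup_{u}\|\eta(u)\|_{n}\bigr),
\end{equation}
so that solutions are unique. Let $Q_{\lambda}$ be the spectral projection of
$A$ for $[1,\lambda]$. The operators $Q_{\lambda}\pi(X(t))$ are bounded and
norm--continuous on the range of $Q_{\lambda}$, so we may solve
$\dot\xi_{\lambda}=Q_{\lambda}\pi(X)\xi_{\lambda}$,
$\xi_{\lambda}(s)=Q_{\lambda}v$ there. Since
$(\dot\xi_{\lambda},\xi_{\lambda})_{n}=(\pi(X)\xi_{\lambda},\xi_{\lambda})_{n}$,
we may use \eqref{eq:energy}, first with $n=r$ and then with any $n$, to get
\begin{equation}\label{eq:galerkin}
\|\xi_{\lambda}(t)\|_{n}\leq e^{C_{n}\|X\|_{r}}
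\bigl(\|v\|_{n}+C_{n}\|X\|_{n+r}\,e^{2C_{r}\|X\|_{2r}}\|v\|_{r}\bigr).
\end{equation}
Hence $\dot\xi_{\lambda}-\pi(X)\xi_{\lambda}=(Q_{\lambda}-1)\pi(X)\xi_{\lambda}$
is $O(\lambda^{-1})$ in every norm. By \eqref{eq:gronwall}, applied to
differences, the $\xi_{\lambda}$ converge in $C^{1}(I,V)$ to a solution. It
satisfies \eqref{eq:galerkin}, and therefore \eqref{eq:tame flow}.
\epf

\rem Let $\pi$ be a representation by skew--symmetric operators on a Hilbert
scale $V$ such that
\begin{equation}\label{eq:TL}
\|\pi(X)v\|_{n}\leq|X|_{n+1}\|v\|_{n+1},\qquad
\|[A,\pi(X)]v\|_{n}\leq|X|_{A,n+1}\|v\|_{n+1},
\end{equation}
where the $|\cdot|$ are continuous semi--norms on $\cL$. These are the
hypotheses of \cite{TL}. By \cite[\S 3.1 and thm.~3.2.1]{TL}, (F1) holds and
the norm of $P^{V}_{X}(t,s)$ on $\cD(A^{n})$ is at most
$\exp(2n\sup_{u}|X(u)|_{A,n})$. Thus $V$ has a flow.

\section{The group of paths}\label{se:paths}

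A {\it tame Lie algebra} is a tame space $\cL$ with a Lie bracket satisfying
\eqref{eq:bracket}. In this section and the next, $\cL$ is a tame Lie algebra
whose adjoint representation has a tame flow, which we denote by
$P_{X}(t,s)$. The constructions of this section adapt those of
\cite[\S 1.14]{DK} and \cite{Le1,Le2}.

\subsection{Smooth dependence on the path}

Let $V$ be a module with a flow, and $Y\in\cL$. Then
\begin{equation}\label{eq:covariance}
P^{V}_{X}(t,s)\pi(Y)v=\pi(P_{X}(t,s)Y)P^{V}_{X}(t,s)v,
\end{equation}
since both sides solve the same initial value problem. In particular, the
$P_{X}(t,s)$ are automorphisms of $\cL$. For $X,Z\in\cP$, set
\begin{equation}
\Theta^{t}_{X}(Z)=\int_{0}^{t}P_{X}(t,u)Z(u)du,\qquad\Theta=\Theta^{1}.
\end{equation}
Thus $\eta(t)=\Theta^{t}_{X}(Z)$ is the solution of
\begin{equation}\label{eq:eta}
\dot\eta=[X,\eta]+Z,\qquad\eta(0)=0.
\end{equation}
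We regard $\Theta$ as an $\cL$--valued one--form on $\cP$, and write
$\partial_{Z}$ for the derivative with respect to $X$ in the direction $Z$.

\begin{lemma}\label{le:smooth}
The map $F:\cP\times C(I^{2},\cL)\to C(I^{2},\cL)$ given by
$F(X,w)(t,s)=P_{X}(t,s)w(t,s)$ is smooth tame. If $V$ has a flow, then
$(X,v)\mapsto P^{V}_{X}(t,0)v$ is smooth and
\begin{equation}\label{eq:derivative}
\partial_{Z}P^{V}_{X}(t,0)v=\pi(\Theta^{t}_{X}(Z))P^{V}_{X}(t,0)v.
\end{equation}
\end{lemma}
\pf
By \eqref{eq:difference} and \eqref{eq:covariance},
\[
\partial_{Z}P^{V}_{X}(t,s)v=
\pi\Bigl(\int_{s}^{t}P_{X}(t,u)Z(u)du\Bigr)P^{V}_{X}(t,s)v,
\]
the difference quotients converging uniformly for $(t,s,v)$ in compact sets.
Now $F$ is tame by lemma \ref{le:flow} and \eqref{eq:tame flow}, and it is
linear in $w$. For $V=\cL$, the formula expresses $DF$ as a composite of $F$
with tame linear and bilinear maps. By induction, all derivatives of $F$
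exist and are tame. In particular, $(X,Z)\mapsto\Theta^{\bullet}_{X}(Z)$ is a
smooth tame map $\cP\times\cP\to\cP$. The same induction, applied to
\eqref{eq:derivative}, proves the second claim.
\epf

\subsection{The group law and the Maurer--Cartan form}

Define
\begin{equation}
(X*Y)(t)=X(t)+P_{X}(t,0)Y(t),\qquad X^{-1}(t)=-P_{X}(0,t)X(t).
\end{equation}
The {\it velocity} of a smooth curve $s\mapsto X_{s}$ in $\cP$ is the curve
$\nu(X_{s})=\Theta_{X_{s}}(\partial_{s}X_{s})$ in $\cL$.

\begin{proposition}\label{pr:paths}
\hfill
\begin{enumerate}
\item[(i)] $(\cP,*)$ is a tame Lie group with identity $0$. If $V$ has a
flow, then $P^{V}_{X*Y}(t,0)=P^{V}_{X}(t,0)P^{V}_{Y}(t,0)$.
\item[(ii)] $\nu(X_{s}*Y_{s})=\nu(X_{s})+P_{X_{s}}(1,0)\nu(Y_{s})$. In
particular, $\Theta$ is right--invariant.
\item[(iii)] $\Theta$ satisfies the Maurer--Cartan equation
\begin{equation}\label{eq:MC}
\partial_{Z}\Theta_{X}(W)-\partial_{W}\Theta_{X}(Z)
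=[\Theta_{X}(Z),\Theta_{X}(W)].
\end{equation}
\end{enumerate}
\end{proposition}
\pf
(i) By \eqref{eq:covariance}, $P^{V}_{X}(t,0)P^{V}_{Y}(t,0)v$ solves the
equation defined by $X*Y$. This proves the second claim which, for $V=\cL$,
implies associativity. Clearly $X*X^{-1}=0$. The operations are smooth tame
by lemma \ref{le:smooth}.

(ii) Write $P=P_{X}(t,0)$, $\eta=\Theta^{t}_{X}(\partial_{s}X)$ and
$\zeta=\Theta^{t}_{Y}(\partial_{s}Y)$. By \eqref{eq:derivative},
$\partial_{s}(X*Y)=\partial_{s}X+[\eta,PY]+P\partial_{s}Y$. By \eqref{eq:eta},
\[
\begin{split}
\partial_{t}(\eta+P\zeta)
&=[X,\eta+P\zeta]+\partial_{s}X+[PY,P\zeta]+P\partial_{s}Y\\
&=[X*Y,\eta+P\zeta]+\partial_{s}(X*Y).
\end{split}
\]
Hence $\eta+P\zeta=\Theta^{t}_{X*Y}(\partial_{s}(X*Y))$.

(iii) Let now $\eta=\Theta^{t}_{X}(Z)$ and $\zeta=\Theta^{t}_{X}(W)$. The
curves $\partial_{Z}\zeta$, $\partial_{W}\eta$ and $[\eta,\zeta]$ solve
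\eqref{eq:eta} with inhomogeneous terms $[Z,\zeta]$, $[W,\eta]$ and
$[Z,\zeta]+[\eta,W]$ respectively. By uniqueness,
$\partial_{Z}\zeta-\partial_{W}\eta=[\eta,\zeta]$.
\epf

Call a smooth curve $I\to\cP$ {\it horizontal} if its velocity vanishes, and
let $\cN$ be the set of endpoints of horizontal curves starting at $0$. By
(ii), pointwise products and inverses of horizontal curves are horizontal.
Since constant curves are horizontal too, $\cN$ is a normal subgroup of
$\cP$, and the two ends of any horizontal curve are congruent modulo $\cN$.
The quotient $\cP/\cN$ is the Thurston group of $\cL$, built here from
continuous paths. By \eqref{eq:derivative}, for any module with a flow,
\begin{equation}\label{eq:trivial}
P^{V}_{X}(1,0)=1\qquad\text{if }X\in\cN.
\end{equation}

\section{Canonical coordinates}\label{se:coordinates}

\subsection{Ordering by frequency}

Let $I_{k}=[1-e^{-k},1-e^{-k-1}]$. Choose continuous functions $\phi_{k}$
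supported in $I_{k}$, with $\int\phi_{k}=1$ and $0\leq\phi_{k}\leq Ce^{k}$.
With $\Delta_{k}$ as in \eqref{eq:blocks}, set
\begin{equation}
\sigma x(t)=\sum_{k\geq0}\phi_{k}(t)\Delta_{k}x,\qquad x\in\cL.
\end{equation}
Since $e^{k}\Delta_{k}x\to0$, the path $\sigma x$ is continuous on $I$. The
map $\sigma:\cL\to\cP$ is linear, with
$\|\sigma x\|_{n}\leq C_{n}\|x\|_{n+b+1}$ and $\int_{0}^{1}\sigma x=x$. Let
$\theta=\sigma^{*}\Theta$, that is
\begin{equation}
\theta_{x}(y)=\int_{0}^{1}P_{\sigma x}(1,t)\,\sigma y(t)\,dt.
\end{equation}
This is a smooth tame one--form on $\cL$ which satisfies the Maurer--Cartan
equation, and $\theta_{0}=\id$. The following is the key estimate of the
paper.

\begin{theorem}\label{th:smoothing}
There are a convex open neighbourhood $U$ of $0$ in $\cL$ and an integer $a$
such that, for all $x\in U$, $y\in\cL$ and $n\geq0$,
\begin{equation}\label{eq:smoothing}
\|\theta_{x}(y)-y\|_{n}\leq C_{n}\|x\|_{n+a}\|y\|_{0}.
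\end{equation}
Moreover, $\theta_{x}$ is invertible for $x\in U$, and
$(x,y)\mapsto\theta_{x}^{-1}(y)$ is smooth tame.
\end{theorem}
\pf
Let $K_{x}=\theta_{x}-1$. By \eqref{eq:backward},
$P_{X}(1,t)Y-Y=\int_{t}^{1}P_{X}(1,u)[X(u),Y]du$. Since the intervals $I_{k}$
are arranged in increasing order, it follows that
\begin{equation}\label{eq:K}
K_{x}y=\sum_{k\leq l}\;\iint_{t\leq u}\phi_{l}(u)\phi_{k}(t)\,
P_{\sigma x}(1,u)[\Delta_{l}x,\Delta_{k}y]\,dt\,du.
\end{equation}
Choose $r$ so that \eqref{eq:bracket} holds, and \eqref{eq:tame flow} holds
near $X=0$. Set $c=2r+2b+1$. For $k\leq l$ and any $m$, \eqref{eq:blocks}
gives
\[
\|\Delta_{l}x\|_{m}\leq Ce^{l(m-n-c+b)}\|x\|_{n+c},\qquad
\|\Delta_{k}y\|_{m}\leq Ce^{l(m+b)}\|y\|_{0}.
\]
In both terms on the right of \eqref{eq:bracket} the two indices add up to
$n+2r$. Therefore
\[
\|[\Delta_{l}x,\Delta_{k}y]\|_{n}\leq C_{n}e^{-l}\|x\|_{n+c}\|y\|_{0}.
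\]
Let $a=r+c$. If $\sigma x$ is close to $0$ and $\|x\|_{a}\leq1$, then by
\eqref{eq:tame flow}
\[
\begin{split}
\|P_{\sigma x}(1,u)[\Delta_{l}x,\Delta_{k}y]\|_{n}
&\leq C_{n}e^{-l}\bigl(\|x\|_{n+a}+\|\sigma x\|_{n+r}\|x\|_{a}\bigr)\|y\|_{0}\\
&\leq C_{n}e^{-l}\|x\|_{n+a}\|y\|_{0}.
\end{split}
\]
As $\sum_{k\leq l}e^{-l}<\infty$, \eqref{eq:smoothing} follows from
\eqref{eq:K}.

Take $U$ so small that $C_{0}\|x\|_{a}\leq1/2$ on $U$. For $j\geq1$ we then
have
\[
\|K_{x}^{j}y\|_{n}\leq2^{1-j}C_{n}\|x\|_{n+a}\|y\|_{0}.
\]
The series $\sum_{j\geq0}(-K_{x})^{j}y$ thus converges, locally uniformly in
each norm, to an inverse of $\theta_{x}$. This is continuous in $(x,y)$ and
satisfies $\|\theta_{x}^{-1}y\|_{n}\leq\|y\|_{n}+2C_{n}\|x\|_{n+a}\|y\|_{0}$.
It is smooth tame by theorem \ref{th:hamilton}(i).
\epf

\subsection{The non--linear evolution equation}

Let $\cC$ be the space of $C^{1}$ paths $x:I\to\cL$ with $x(0)=0$. It is a
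tame space, being identified with $\cP$ by $x\mapsto\dot x$. On the open set
of paths with values in $U$, consider the smooth tame map
\begin{equation}
\Gamma(x)=\theta_{x}(\dot x)\in\cP.
\end{equation}

\begin{proposition}\label{pr:evolution}
$\Gamma$ maps a convex open neighbourhood $\cC_{0}$ of $0$ in $\cC$
bijectively onto an open neighbourhood $\cO$ of $0$ in $\cP$, with smooth
tame inverse. The map $\eps:\cO\to U$ defined by $\eps(\Gamma x)=x(1)$ has
the following properties.
\begin{enumerate}
\item[(i)] $\eps^{*}\theta=\Theta$.
\item[(ii)] There is an open neighbourhood $U_{0}$ of $0$ in $U$ such that
$\sigma U_{0}\subset\cO$ and $\eps\sigma=\id$ on $U_{0}$.
\item[(iii)] If $X,X'\in\cO$ and $\eps X=\eps X'$, then $X$ and $X'$ are
congruent modulo $\cN$.
\item[(iv)] There is a neighbourhood $\cO_{1}$ of $0$ with
$\cO_{1}*\cO_{1}\subset\cO$ such that, for $X,Y\in\cO_{1}$, $\eps(X*Y)$
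depends only on $\eps X$ and $\eps Y$.
\end{enumerate}
\end{proposition}
\pf
Let $y\in\cC$ and $\eta=\theta_{x}(y)$. Then
\[
D\Gamma(x)y=(\partial_{y}\theta)_{x}(\dot x)+\theta_{x}(\dot y),\qquad
\dot\eta=(\partial_{\dot x}\theta)_{x}(y)+\theta_{x}(\dot y).
\]
Subtracting and using the Maurer--Cartan equation, we find
\[
D\Gamma(x)y=\dot\eta-[\Gamma x,\eta].
\]
By \eqref{eq:eta} and theorem \ref{th:smoothing}, the equation
$D\Gamma(x)y=Z$ therefore has the unique solution
\begin{equation}\label{eq:inverse}
y(t)=\theta_{x(t)}^{-1}\,\Theta^{t}_{\Gamma x}(Z).
\end{equation}
This is a smooth tame function of $(x,Z)$ with values in $C(I,\cL)$. So is
$\dot y=\theta_{x}^{-1}\bigl(Z-(\partial_{y}\theta)_{x}(\dot x)\bigr)$, and
$y$ is thus smooth tame with values in $\cC$. The first assertion now follows
from theorem \ref{th:hamilton}(ii), and (i) is \eqref{eq:inverse} at $t=1$.

(ii) The map $f=\eps\sigma$ is defined near $0$, and $f(0)=0$,
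$f^{*}\theta=\theta$. For $x$ close to $0$, the paths $t\mapsto tx$ and
$t\mapsto f(tx)$ lie in $\cC_{0}$ and have the same image under $\Gamma$.
They therefore coincide.

(iii) Let $X=\Gamma x$ and $X'=\Gamma x'$. The curve
$X_{s}=\Gamma((1-s)x+sx')$ lies in $\cO$ and $\eps$ is constant along it. By
(i), it is horizontal.

(iv) Take $\cO_{1}=\Gamma(\cC_{1})$, where $\cC_{1}\subset\cC_{0}$ is a small
convex open neighbourhood of $0$. If $X,X',Y,Y'\in\cO_{1}$ satisfy
$\eps X=\eps X'$ and $\eps Y=\eps Y'$, the horizontal curves $X_{s}$ and
$Y_{s}$ just constructed stay in $\cO_{1}$. Then $X_{s}*Y_{s}$ is a
horizontal curve in $\cO$. By (i) and the injectivity of $\theta$, the map
$\eps$ is constant along it.
\epf

\section{Integrating Lie algebras}\label{se:integrating}

\subsection{Regularity and periods}

Let $\cG$ be a Lie group with Lie algebra $\cL$. For $X\in C(I,\cL)$, there
is at most one $C^{1}$ path $p_{X}$ in $\cG$ with
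$\dot p_{X}p_{X}^{-1}=X$ and $p_{X}(0)=1$, and we write $\evol(X)=p_{X}(1)$.
The group is {\it regular} if $\evol$ is defined and smooth on
$C^{\infty}(I,\cL)$. We shall use Lie's second theorem in the following form
\cite[thm.~8.1]{Mi}: a continuous homomorphism from the Lie algebra of a
connected and simply connected Lie group to that of a regular one is the
differential of a unique smooth homomorphism.

\defn A tame Lie group is {\it tamely regular} if $\evol$ is defined and
smooth tame on $C(I,\cL)$. Such a group is in particular regular.

\defn Let $\cL$ be a tame Lie algebra whose adjoint representation has a tame
flow. An element $x\in\cL$ is a {\it period} if $\sigma x\in\cN$. The periods
are {\it discrete} if $0$ is isolated among them.
\medskip

The next theorem shows that the last condition does not depend on the choice
of $\sigma$.

\subsection{The integration theorem}

\begin{theorem}\label{th:main}
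Let $\cL$ be a tame Lie algebra.
\begin{enumerate}
\item[(i)] If the adjoint representation has a tame flow, then $\cL$ is the
Lie algebra of a local Lie group with smooth tame operations. It is the Lie
algebra of a regular Lie group if and only if its periods are discrete.
\item[(ii)] $\cL$ is the Lie algebra of a tamely regular Lie group if and
only if the adjoint representation has a tame flow and the periods are
discrete.
\end{enumerate}
When the conditions in {\rm(ii)} hold, the Thurston group $\cP/\cN$ is a
connected, simply connected and tamely regular Lie group with Lie algebra
$\cL$, and
\begin{equation}\label{eq:product}
\Phi(x)=\lim_{k\to\infty}\exp(\Delta_{k}x)\cdots\exp(\Delta_{0}x)
\end{equation}
is a diffeomorphism from a neighbourhood of $0$ onto a neighbourhood of $1$.
\end{theorem}

We first prove three results under the assumption that the adjoint
representation has a tame flow.

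\begin{lemma}\label{le:local}
The operations $x\cdot y=\eps(\sigma x*\sigma y)$ and
$x^{-1}=\eps((\sigma x)^{-1})$ make a neighbourhood of $0$ in $\cL$ into a
local Lie group with right Maurer--Cartan form $\theta$ and Lie algebra $\cL$.
\end{lemma}
\pf
By (ii) and (iv) of proposition \ref{pr:evolution},
$\eps(X*Y)=\eps X\cdot\eps Y$ for $X,Y$ close to $0$. The group axioms
therefore descend from $\cP$. Since $\Theta$ is right--invariant,
$\sigma^{*}\Theta=\theta$ and $\eps^{*}\theta=\Theta$, the form $\theta$ is
right--invariant. As $\theta_{0}=\id$, it is the Maurer--Cartan form of the
local group. It thus satisfies the Maurer--Cartan equation for the bracket of
that group as well as for the bracket of $\cL$, and the two brackets agree.
\epf

\begin{proposition}\label{pr:quotient}
Let $\cN'\supset\cN$ be a normal subgroup of $\cP$ such that $0$ is isolated
in $\sigma^{-1}(\cN')$, and let $q:\cP\to\cG=\cP/\cN'$ be the quotient map.
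Then $\cG$ is a connected, tamely regular Lie group with Lie algebra $\cL$.
Moreover $\evol=q$, and $\Phi=q\sigma$ is a chart near $0$. If $\cN'=\cN$,
then $\cG$ is simply connected.
\end{proposition}
\pf
By proposition \ref{pr:evolution}(iii),
\begin{equation}\label{eq:factor}
q(X)=\Phi(\eps X)\qquad\text{if }X\in\cO\text{ and }\eps X\in U_{0}.
\end{equation}
Suppose that $x,y$ are close to $0$ and $\Phi(x)=\Phi(y)$. Then
$Z=\sigma x*(\sigma y)^{-1}$ lies in $\cN'$ and is close to $0$. By
\eqref{eq:factor}, $\sigma\eps Z\in\cN'$, so that $\eps Z=0$. Proposition
\ref{pr:evolution}(iv) now gives $x=\eps(Z*\sigma y)=\eps(0*\sigma y)=y$.
Thus $\Phi$ is injective on an open neighbourhood $W\subset U_{0}$ of $0$.

Give $\cG$ the quotient topology, for which it is a connected topological
group. Let $q(X_{0})=\Phi(y_{0})$ with $y_{0}\in W$. For $X$ close to $X_{0}$,
the path $X*X_{0}^{-1}*\sigma y_{0}$ is close to $\sigma y_{0}$ and is
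congruent to $X$. By \eqref{eq:factor}, $q(X)\in\Phi(W)$ and
\[
\Phi^{-1}q(X)=\eps(X*X_{0}^{-1}*\sigma y_{0}).
\]
Hence $\Phi$ is a homeomorphism of $W$ onto an open set, and $\Phi^{-1}q$ is
smooth tame on the preimage of that set. The subgroup $\{1\}$ is locally
closed, hence closed, so $\cG$ is Hausdorff. Take as charts the maps
$x\mapsto q(\sigma x*B)$, $x\in W$, for $B\in\cP$. In these charts, the
transition maps, the multiplication, the inversion and $q$ are all composites
of $\Phi^{-1}q$ with smooth tame maps into $\cP$. Therefore $\cG$ is a tame
Lie group and $q$ is smooth tame. By \eqref{eq:factor}, $\Phi$ identifies
$\cG$ near $1$ with the local group of lemma \ref{le:local}.

If $X=\Gamma x$ is close to $0$, then $p_{X}=\Phi\circ x$ has logarithmic
derivative $\theta_{x}(\dot x)=X$ and endpoint $q(X)$. Whenever $p_{X}$
exists, $\Ad(p_{X}(t))=P_{X}(t,0)$ by uniqueness for \eqref{eq:adjoint}. It
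follows that $p_{X}p_{Y}$ has logarithmic derivative $X*Y$. Since $\cP$ is
connected, each of its elements is a product of elements close to $0$. So
$p_{X}$ exists for all $X$, and $p_{X}(1)=q(X)$. The identity
$p_{X}=p_{X*X_{0}^{-1}}\,p_{X_{0}}$ shows also that $p_{X}(t)$ is jointly
continuous in $(X,t)$.

Finally, let $\cN'=\cN$. Any loop in $\cG$ based at $1$ is homotopic to a
$C^{1}$ loop, which is of the form $p_{X}$ with $X\in\cN$. If $X_{s}$ is a
horizontal curve from $0$ to $X$, the loops $p_{X_{s}}$ contract it.
\epf

\begin{proposition}\label{pr:subgroup}
Let $\cG'$ be a regular Lie group and $j$ a homomorphism from $\cL$ to its
Lie algebra which is a topological embedding. Then the periods of $\cL$ are
discrete. Moreover, there are a connected, tamely regular Lie group $\cG$
with Lie algebra $\cL$ and an injective smooth homomorphism $\cG\to\cG'$ with
differential $j$.
\end{proposition}
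\pf
The form $\Theta$ is right--invariant and satisfies \eqref{eq:MC}, so
$\Theta_{0}$ is a homomorphism from the Lie algebra of $\cP$ to $\cL$. Since
$\cP$ is contractible, $j\Theta_{0}$ integrates to a smooth homomorphism
$\Psi:\cP\to\cG'$. By right--invariance, $d\Psi\,\Psi^{-1}=j\Theta$. Hence
$\Psi$ is constant along horizontal curves, and $\cN'=\ker\Psi$ contains
$\cN$. The differential of $\Psi\sigma$ at $0$ is $j$. Lemma
\ref{le:isolated}, applied in a chart of $\cG'$, shows that $0$ is isolated
in $\sigma^{-1}(\cN')$ and a fortiori in $\sigma^{-1}(\cN)$. We may now take
$\cG=\cP/\cN'$, by proposition \ref{pr:quotient}.
\epf

\noindent{\sc Proof of theorem \ref{th:main}.}
Part (i) follows from lemma \ref{le:local}, from proposition
\ref{pr:quotient} with $\cN'=\cN$, and from proposition \ref{pr:subgroup}
with $j=\id$. Proposition \ref{pr:quotient} also gives the sufficiency in
(ii) and the final assertions. Indeed, the product in \eqref{eq:product} is
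the value of $p_{\sigma x}$ at $1-e^{-k-1}$, and so converges to
$p_{\sigma x}(1)=q(\sigma x)$.

It remains to show that the adjoint representation of a tamely regular group
has a tame flow. If $Y$ solves \eqref{eq:adjoint}, then $\Ad(p_{X}^{-1})Y$ is
constant, and conversely. So (F1) holds, with
\[
P_{X}(t,s)=\Ad(p_{X}(t)p_{X}(s)^{-1})=\Ad(\evol(X_{t,s})),
\]
where $X_{t,s}(u)=(t-s)X(s+u(t-s))$. The map
$(X,Y)\mapsto\Ad(\evol(X))Y$ is tame and linear in $Y$. Rescaling $Y$ in a
tame estimate near $(X_{0},0)$ gives \eqref{eq:tame flow} for $(t,s)=(1,0)$,
near any $X_{0}$. Now $X_{t,s}$ is continuous in $(X,t,s)$ and
$\|X_{t,s}\|_{n}\leq\|X\|_{n}$. Since $I^{2}$ is compact, finitely many such
estimates give \eqref{eq:tame flow} uniformly in $(t,s)$.
\epf

\subsection{Representations}

Periods can be detected without any group at hand.

\begin{theorem}\label{th:rep}
Let $\cL$ be a tame Lie algebra whose adjoint representation has a tame flow,
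and let $(\pi,V)$ be a module with a flow.
\begin{enumerate}
\item[(i)] If $x\mapsto\pi(x)v$ is a topological embedding of $\cL$ in $V$ for
some $v\in V$, then the periods of $\cL$ are discrete.
\item[(ii)] If the periods are discrete, then $\pi$ is the differential of a
smooth linear action of $\cG=\cP/\cN$ on $V$. If $\pi$ is skew--symmetric for
a continuous inner product on $V$, this action extends to a strongly
continuous unitary representation on the Hilbert space completion.
\end{enumerate}
\end{theorem}
\pf
(i) By lemma \ref{le:smooth}, $f(x)=P^{V}_{\sigma x}(1,0)v-v$ is smooth and
$Df(0)x=\pi(x)v$. By \eqref{eq:trivial}, every period is a zero of $f$. The
claim follows from lemma \ref{le:isolated}.

(ii) By proposition \ref{pr:paths}(i) and \eqref{eq:trivial},
$X\mapsto P^{V}_{X}(1,0)$ descends to an action of $\cG$. This is smooth
because $q$ has smooth local sections, and its differential is $\pi$ by
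\eqref{eq:derivative}. In the skew--symmetric case, solutions of
$\dot\xi=\pi(X)\xi$ have constant norm. The action is then by isometries, and
its strong continuity passes from $V$ to the completion.
\epf

Combining this with proposition \ref{pr:energy} and the remark following it,
we obtain a form of \cite[thm.~5.2.1]{TL} in which the group is part of the
conclusion.

\begin{corollary}
Let $\cL$ be a Hilbert scale with a Lie bracket satisfying \eqref{eq:bracket},
whose adjoint representation satisfies \eqref{eq:energy}. Let $\pi$ be a
skew--symmetric representation satisfying \eqref{eq:TL}, such that
$X\mapsto\pi(X)v$ is a topological embedding $\cL\to V$ for some $v\in V$.
Then $\cL$ is the Lie algebra of a connected and simply connected regular Lie
group, and $\pi$ exponentiates to a unitary representation of it.
\end{corollary}

\section{Applications}\label{se:applications}

We shall twice use Trotter's formula
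\[
\exp(X+Y)=\lim_{k\to\infty}\bigl(\exp(X/k)\exp(Y/k)\bigr)^{k}.
\]
It holds in any Lie group whose map $\evol$ is defined and continuous on
$C(I,\cL)$ \cite{Han}. If $S$ is a closed subgroup of such a group, let
\[
\fl(S)=\{X\in\cL\mid\exp(\IR X)\subset S\}.
\]
By Trotter's formula, this is a closed linear subspace. It is invariant under
$\Ad(S)$, and is therefore a Lie subalgebra.

\subsection{Closed subgroups of diffeomorphism groups}

Let $M$ be a compact manifold. The group $\Diff(M)$ is regular \cite{Mi}, and
$\evol$ is continuous on $C(I,\Vect(M))$ by the standard theory of ordinary
differential equations. Lie group structures on its subgroups are usually
obtained from an implicit function theorem adapted to the geometry at hand,
as was done for volume forms and symplectic forms by Ebin and Marsden
\cite{EM}, or from Omori's Frobenius theorem \cite{Om}. The following result
reduces the question to one about a Fr\'echet space. We grade $\Vect(M)$ and
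its subspaces by the Sobolev norms.

\begin{theorem}
Let $S$ be a closed subgroup of $\Diff(M)$ such that $\fs=\fl(S)$ is a tame
space. Then $S$ has a Lie group structure with Lie algebra $\fs$, for which
the inclusion in $\Diff(M)$ is smooth and the identity component is tamely
regular.
\end{theorem}
\pf
$\Vect(M)$ is the Hilbert scale of $A=(1+\nabla^{*}\nabla)^{1/2}$. Its bracket
satisfies \eqref{eq:bracket} and \eqref{eq:energy}, by the product and
commutator estimates of Moser and Kato--Ponce \cite[\S\S 3.1, 3.6]{Ta} and
because the symmetric part of a Lie derivative has order zero. The adjoint
representation thus has a tame flow, namely
$P_{X}(t,s)=\Ad(p_{X}(t)p_{X}(s)^{-1})$. Let $X\in C(I,\fs)$. Approximating
$X$ by step functions exhibits $p_{X}(t)$ as a limit of products of
exponentials of elements of $\fs$, so that $p_{X}(t)\in S$. Hence
$P_{X}(t,s)$ preserves $\fs$, and $\fs$ is a tame Lie algebra whose adjoint
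representation has a tame flow.

By proposition \ref{pr:subgroup}, the subgroup
$S_{0}=\{p_{X}(1)\mid X\in C(I,\fs)\}$ of $S$ is a tamely regular Lie group
with Lie algebra $\fs$. Conjugation by $g\in S$ preserves $S_{0}$. It is
smooth on $S_{0}$, being induced by the continuous linear map $\Ad(g)$ of
$C(I,\fs)$. The Lie group structure of $S_{0}$ therefore extends to $S$ by
translation.
\epf

The hypothesis holds, for instance, when $\fs$ is the image of a tame
projection of $\Vect(M)$. For volume forms and symplectic forms, Hodge theory
provides one. The topology so obtained on $S$ may be finer than the induced
one.

\subsection{Kac--Moody and Borcherds algebras}

Let $\fg=\bigoplus_{j\in\IZ}\fg_{j}$ be a graded complex Lie algebra with the
following properties.
\begin{enumerate}
\item[(G1)] The $\fg_{j}$ are finite--dimensional and $\fh=\fg_{0}$ is
abelian.
\item[(G2)] $\fg$ has an anti--linear anti--involution $*$ with
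$\fg_{j}^{*}=\fg_{-j}$, and a non--degenerate invariant symmetric form
$(\cdot|\cdot)$ with $(\fg_{j}|\fg_{k})=0$ for $j+k\neq0$. The form
$\ip{x}{y}=(x|y^{*})$ is Hermitian, and positive definite on $\fg_{j}$ for
$j\neq0$.
\item[(G3)] There is a $\dd=\dd^{*}\in\fh$ with $[\dd,x]=jx$ for
$x\in\fg_{j}$, and the roots of $\fh$ in $\fg_{j}$ have norm at most $C|j|$.
\end{enumerate}
Such algebras are generalised Kac--Moody algebras in the sense of Borcherds
\cite{B1}. Invariance gives $\ip{[z,x]}{y}=\ip{x}{[z^{*},y]}$. In particular,
each $\fg_{j}$, $j\neq0$, is an orthogonal sum of root spaces, and the roots
are real on $\fh_{\IR}=\{h\in\fh\mid h^{*}=h\}$. Every symmetrisable
Kac--Moody algebra, with its principal gradation, satisfies (G1)--(G3)
\cite[thms.~2.2 and 11.7]{K}.

Define an inner product $(\cdot,\cdot)$ on $\fg$ by making the $\fg_{j}$
orthogonal, using $\ip{\cdot}{\cdot}$ for $j\neq0$ and any inner product on
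$\fh_{\IR}$. Write $\jb{j}=1+|j|$, and let $A$ act on $\fg_{j}$ by $\jb{j}$.
The {\it unitary form} of $\fg$ is $\fk=\{x\in\fg\mid x^{*}=-x\}$. Its
completion $\fk^{\infty}$ for the norms $\|A^{n}x\|$ is a real Hilbert scale.
If $\fg$ is of untwisted affine type, $\fk^{\infty}$ is the usual extension of
a smooth loop algebra by a centre and by the rotations.

For Kac--Moody algebras, the following bound is due to Kac and Peterson
\cite{KP}, and the identity behind it is \cite[lemma 11.6]{K}. We give a proof
which needs only (G1)--(G3).

\begin{lemma}\label{le:KP}
For $x\in\fg_{j}$ and $y\in\fg_{k}$, we have
$\|[x,y]\|\leq C(|j|+|k|)\|x\|\|y\|$.
\end{lemma}
\pf
Let $\fn=\bigoplus_{j>0}\fg_{j}$, let $\mu:\fn\otimes\fn\to\fn$ be the bracket
and $\delta$ its adjoint. Denote by $z_{+},z_{0},z_{-}$ the components of $z$
of positive, zero and negative degree. Let $x,y\in\fn$ be root vectors for
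$\alpha,\beta$, and $u,v\in\fn$. By invariance and the Jacobi identity,
\begin{equation}\label{eq:four}
\ip{\delta[x,y]}{u\otimes v}=([x,y]|[v^{*},u^{*}])
=([x,v^{*}]|[y,u^{*}])-([x,u^{*}]|[y,v^{*}]).
\end{equation}
For the adjoint action of $\fn$ on $\fn\otimes\fn$, we have
\[
\begin{split}
\ip{x\cdot\delta y}{u\otimes v}
&=\ip{y}{[[x^{*},u]_{+},v]+[u,[x^{*},v]_{+}]}\\
&=([x,v^{*}]_{-}|[y,u^{*}])-([x,u^{*}]_{-}|[y,v^{*}]).
\end{split}
\]
Exchanging $x$ and $y$ shows that $-\ip{y\cdot\delta x}{u\otimes v}$ is given
by the same expression with $+$ in place of $-$ in the subscripts. What
remains of \eqref{eq:four} is the contribution of degree zero. Since
$(h|[x,v^{*}]_{0})=\alpha(h)\ip{x}{v}$ for $h\in\fh$, we obtain
\[
\delta[x,y]=x\cdot\delta y-y\cdot\delta x+(\alpha|\beta)(y\otimes x-x\otimes y).
\]
Let $\Omega$ act on the root space of $\alpha$ by $(\alpha|\alpha)$. Applying
$\mu$ to the last formula shows that the self--adjoint operator
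$D=\mu\delta+\Omega$ is a derivation of $\fn$.

The space $\ker\delta=[\fn,\fn]^{\perp}$ generates $\fn$ and is spanned by
root vectors, on which $D=\Omega$. Thus $\fg_{m}$, $m>0$, is spanned by
eigenvectors of $D$ with eigenvalues $\sum_{i}(\alpha_{i}|\alpha_{i})$, where
the $\alpha_{i}$ are roots whose degrees are positive and add up to $m$. By
(G3), $D\leq Cm^{2}$ and $-\Omega\leq Cm^{2}$ on $\fg_{m}$. Hence
$\mu\delta\leq Cm^{2}$ there, which proves the lemma for $j,k>0$.

If $j>0>k$ and $j+k>0$, use $\ip{[y,x]}{z}=\ip{x}{[y^{*},z]}$ with
$z\in\fg_{j+k}$. The other cases in which $j,k,j+k\neq0$ follow by
antisymmetry and by applying $*$. If $jk=0$, the claim follows from (G3). It
does too if $j+k=0$, since $(h|[x,y])=([h,x]|y)$ and the form is
non--degenerate on $\fh$.
\epf

\begin{lemma}\label{le:graded}
Let $W=\bigoplus_{k\in\IZ}W_{k}$ be a graded $\fg$--module with an inner
product for which the $W_{k}$ are orthogonal, and let $A$ act on $W_{k}$ by
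$\jb{k}$. Assume that
\begin{align}
\|xw\|&\leq C(\jb{j}+\jb{k})\|x\|\|w\|&&(x\in\fg_{j},\ w\in W_{k}),
\label{eq:W1}\\
|\re(xw,w)|&\leq C\|x\|_{1}\|w\|^{2}&&(x\in\fk,\ w\in W).\label{eq:W2}
\end{align}
Then the action of $\fk$ extends to one of $\fk^{\infty}$ on the Hilbert scale
$W^{\infty}$ of $A$, with
\[
\|xw\|_{n}\leq C_{n}(\|x\|_{n+1}\|w\|_{1}+\|x\|_{1}\|w\|_{n+1}),
\]
and \eqref{eq:energy} holds with $r=2$.
\end{lemma}
\pf
We have
\[
\jb{j+k}^{n}(\jb{j}+\jb{k})\leq C_{n}(\jb{j}^{n+1}+\jb{k}^{n+1})
\]
and
\[
|\jb{j+k}^{n}-\jb{k}^{n}|(\jb{j}+\jb{k})
\leq C_{n}(\jb{j}^{n+1}+\jb{j}\jb{k}^{n}).
\]
Use \eqref{eq:W1}, Young's inequality $\ell^{1}*\ell^{2}\subset\ell^{2}$ and
the bound $\sum_{k}\|w_{k}\|\leq C\|w\|_{1}$, together with its analogue for
$x$. The first inequality then gives the stated estimate. The second gives
\[
\|A^{n}xw-xA^{n}w\|\leq C_{n}(\|x\|_{n+1}\|w\|_{1}+\|x\|_{2}\|w\|_{n}).
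\]
Together with \eqref{eq:W2} for the vector $A^{n}w$, this is
\eqref{eq:energy}.
\epf

\begin{theorem}\label{th:KM}
Let $\fg$ satisfy {\rm(G1)--(G3)}. Then $\fk^{\infty}$ is the Lie algebra of a
local Lie group. Assume further that $\fg$ is a symmetrisable Kac--Moody
algebra, or that its centre is trivial. Then $\fk^{\infty}$ is the Lie algebra
of a connected, simply connected and tamely regular Fr\'echet Lie group $\cK$.

In the Kac--Moody case, every irreducible highest weight module $L(\Lambda)$,
with $\Lambda\in\fh_{\IR}^{*}$ dominant integral, exponentiates to a unitary
representation of $\cK$. The exponentials of $i\fh_{\IR}$ and of the
subalgebras $\mathfrak{su}(2)$ attached to the simple roots generate a dense
subgroup of $\cK$.
\end{theorem}
\pf
The adjoint module satisfies \eqref{eq:W1} by lemma \ref{le:KP}. For
$x\in\fk$, we have $\re\ip{[x,w]}{w}=0$. The forms $\ip{\cdot}{\cdot}$ and
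$(\cdot,\cdot)$ differ only on $\fh$, so that
\[
|\re([x,w],w)|\leq C\|[x,w]_{0}\|\|w_{0}\|\leq C\|x\|_{1}\|w\|^{2},
\]
which is \eqref{eq:W2}. By lemma \ref{le:graded} and proposition
\ref{pr:energy}, $\fk^{\infty}$ is a tame Lie algebra whose adjoint
representation has a tame flow. The first claim follows from theorem
\ref{th:main}.

Let $\fg$ be a Kac--Moody algebra. The module $W=L(\Lambda)$ is unitary
\cite[thm.~11.7]{K}, so \eqref{eq:W2} holds. Grade it by letting $W_{-m}$ be
the sum of the weight spaces with $(\Lambda-\lambda)(\dd)=m$. Let $u_{a}$ be
an orthonormal basis of root vectors of $\fn$, and $\rho$ a Weyl vector. The
Casimir operator acts as the scalar $(\Lambda+2\rho|\Lambda)$
\cite[cor.~2.6]{K}. On the weight space of $\lambda$ we therefore have
\[
2\sum_{a}u_{a}^{*}u_{a}=(\Lambda+2\rho|\Lambda)-(\lambda+2\rho|\lambda)
\leq C\jb{m}^{2}.
\]
By the Cauchy--Schwarz inequality, this gives \eqref{eq:W1} for $j>0$. The
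case $j<0$ follows by taking adjoints, and the case $j=0$ is clear. Hence
$L(\Lambda)^{\infty}$ has a tame flow.

We now apply theorem \ref{th:rep}(i) to a finite direct sum $V$ of modules.
Its first summand is $\fk^{\infty}$, and the first component of $v$ is
$i\dd$. The map $x\mapsto[x,i\dd]$ has kernel $i\fh_{\IR}$, and is a
topological embedding on the closed subspace $\{x_{0}=0\}$, which has finite
codimension. It therefore suffices to choose the other components of $v$ so
that no non--zero element of $i\fh_{\IR}$ annihilates them all. Indeed,
$x\mapsto\pi(x)v$ is then injective with closed range. If the centre is
trivial, finitely many elements of $\fk$ will do. In the Kac--Moody case, take
the highest weight vectors of finitely many $L(\Lambda)$ whose highest weights
span $\fh^{*}$. The periods are thus discrete, and $\cK$ exists by theorem
\ref{th:main}. The $L(\Lambda)$ exponentiate by theorem \ref{th:rep}(ii).

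Finally, let $S$ be the closure of the subgroup in the last claim. The closed
subalgebra $\fl(S)$ contains a set of generators of $\fk$, and so equals
$\fk^{\infty}$. By \eqref{eq:product}, $S$ contains a neighbourhood of $1$,
whence $S=\cK$.
\epf

The Monster Lie algebra is graded by $\IZ^{2}$, with a two--dimensional Cartan
subalgebra and finite--dimensional root spaces. Its roots are $\pm(1,-1)$ and
the pairs $(m,n)$ with $mn>0$. It has an invariant form and an involution
whose associated contravariant form is positive definite on the root spaces,
and the Monster acts faithfully on it, preserving these structures
\cite[\S 6]{B2}. Graded by $j=2m+n$, its complexification satisfies
(G1)--(G3) and has trivial centre. A group of automorphisms of a formal
completion of this algebra was constructed in \cite{CJM}. Theorem \ref{th:KM}
and Lie's second theorem give the following.

\begin{corollary}
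The smooth completion of the unitary form of the Monster Lie algebra is the
Lie algebra of a connected and simply connected regular Fr\'echet Lie group,
on which the Monster acts faithfully by automorphisms.
\end{corollary}

\rem If $\fg$ is infinite--dimensional, the exponential map of $\cK$ is not a
local diffeomorphism at $0$, because its differential at $2\pi i\dd/j$
annihilates $\fk\cap(\fg_{j}\oplus\fg_{-j})$. Nor can $\fk^{\infty}$ be
replaced by its complexification in theorem \ref{th:KM}. Solving
\eqref{eq:adjoint} with $X=\dd$ multiplies the component of degree $j$ by
$e^{tj}$, which does not preserve rapid decay. The complexification therefore
belongs to no regular Lie group.

\end{document}
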